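\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\lm}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Symmetry and global bifurcation diagram]
{Symmetry and global bifurcation diagram for Grad-Shafranov type equations on convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Grad-Shafranov type equations on convex planar domains, with an arbitrary
non-negative profile and no restriction on the current. Every solution inherits all the
symmetries of the domain, including the rotations, which moving planes do not reach. If the
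domain is invariant under some rotation, for instance if it is centrally symmetric, there is
exactly one solution for each admissible value of the flux on the magnetic axis, and the
diagrams of nested domains never cross. For the power profile all solutions then lie on one
curve. On thin ellipses neither the current nor the energy is monotone along it. The proofs
rest on a hidden convexity in hodograph variables.
\end{abstract}
\maketitle

\section{\bf Introduction}

Let $\om\subset\R^2$ be a smooth bounded convex domain, whose boundary may have flat pieces.
For $\lm\geq0$ we consider the pairs $(\al,\psi)\in\R\times C^2(\ov\om)$ such that
\begin{equation}\label{prob}
\begin{cases}
-\Delta\psi=g(\al+\lm\psi)\quad\mbox{in }\om,\\[1mm]
\int_\om g(\al+\lm\psi)=1,\\[1mm]
\psi=0\quad\mbox{on }\pa\om .
\end{cases}
\end{equation}
We only assume that the profile $g$ is $C^1$ and non-negative. The model case is
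\begin{equation}\label{model}
g(z)=[z]_+^p,\qquad p>1,\qquad |\om|=1 .
\end{equation}
For $\lm>0$ the function $u=\lm\psi$ solves, with $f=g(\al+\cdot)$,
\begin{equation}\label{eq}
-\Delta u=\lm f(u),\quad u>0\quad\mbox{in }\om,\qquad u=0\quad\mbox{on }\pa\om .
\end{equation}
We treat \eqref{eq} for any $\lm>0$ and any non-negative $f\in C^1([0,+\infty))$.

\medskip

Problem \eqref{prob} describes the equilibrium of a plasma in a conducting vessel, and its
analysis goes back to \cite{Te,BeBr}. Bartolucci, Gu, Jevnikar, Wei and Wu \cite{BGJWW},
following \cite{BJ,BJWW}, proved that below a spectral threshold for $\lm$ the solution is
unique and its energy increases with $\lm$. Their result covers general operators and
superlinear subcritical profiles in any dimension. It leaves open what the set of all
solutions looks like and which quantity parametrizes it.

For a general profile, the known answers for \eqref{eq} depend on mirror symmetries. If $\om$
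is symmetric and convex in two orthogonal directions, all solutions are symmetric by the
method of moving planes \cite{GNN}, and they can be parametrized by their maximum, see
\cite{HK} and the related works \cite{Da,DGP}. On general convex domains, uniqueness has just
been obtained for $f(u)=u^p$ in \cite{CLPZZ,BCDT}; this is the case $\al=0$ of \eqref{model}.
Those proofs use scaling and power concavity, whereas for other profiles even the level sets
may fail to be convex \cite{HNS,Zh}.

\medskip

Our first result extends the planar Gidas-Ni-Nirenberg theorem from reflections to all
isometries.

\begin{theorem}\label{thm1}
Every solution of \eqref{eq}, and hence of \eqref{prob}, is invariant under every isometry
which maps $\om$ onto itself.
\end{theorem}

For example, all solutions are even when $\om=-\om$, although $\om$ may have no axis of
symmetry. No stability or minimality is assumed.

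\medskip

{\bf Definition.} {\it We say that $\om$ is balanced if it is invariant under the rotation
$\mathcal R$ of angle $2\pi/n$ about the origin, for some $n\geq2$.}

\medskip

On such domains we obtain the entire diagram. We write $\D$ for the unit disk.

\begin{theorem}\label{thm2}
Let $\om$ be balanced and $M>0$.
\begin{itemize}
\item[1.] \emph{(Uniqueness):} If $f(M)>0$, exactly one pair $(\lm,u)=(\lm_\om(M),u_M)$ solves
\eqref{eq} with $\max u=M$, and it is a $C^1$ function of $M$. If $f(M)=0$ there is none.
\item[2.] \emph{(Spectral property):} The kernel of $-\Delta-\lm f'(u_M)$ in $H^1_0(\om)$ is
trivial if $\lm_\om'(M)\neq0$, and is spanned by $\pa_Mu_M$ otherwise.
\item[3.] \emph{(Comparison):} If $\om'\supsetneq\om$ is smooth, bounded, convex and
$\mathcal R$-invariant, then $\lm_{\om'}(M)<\lm_\om(M)$. In particular, if
$B_a\subset\om\subset B_b$,
$$
b^{-2}\lm_\D(M)\leq\lm_\om(M)\leq a^{-2}\lm_\D(M).
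$$
\end{itemize}
\end{theorem}

Thus, whatever the profile, a solution of \eqref{prob} and its $\lm$ are determined by the
values of $\al+\lm\psi$ at the wall and at the magnetic axis. There are no secondary
bifurcations, and the whole diagram is enclosed between two curves given by an ODE. Linear
maps preserve central symmetry, so the case $\om=-\om$ also covers every elliptic operator
$-\sum a_{ij}\pa_{ij}$ with constant coefficients.

\medskip

In the model case the global parameter is
$$
\sigma=\frac{\lm\max\psi}{\al+\lm\max\psi}.
$$

\begin{theorem}\label{thm3}
Let $\om$ be balanced and assume \eqref{model}. For each $\sigma\geq0$ there is exactly one
solution $(\lm,\al,\psi)$ of \eqref{prob}. These are all the solutions, and they form a $C^1$
curve with $\lm(0)=0$ and $\lm(\sigma)\to+\infty$ as $\sigma\to+\infty$. The sign of $\al$ is
that of $1-\sigma$.
\end{theorem}

Neither $\lm$ nor the energy $\mathcal E=\frac12\int_\om|\nabla\psi|^2$ can replace $\sigma$.
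So the uniqueness and monotonicity of \cite{BGJWW,BJWW} do not extend to the whole curve.

\begin{theorem}\label{thm4}
Assume \eqref{model} and let $\om$ be an ellipse with minor semi-axis $\eps\leq\eps_0(p)$. If
$$
C_p\,\eps^{-\frac4{p+1}}<\lm<2^{1-p}\eps^{-2},
$$
then \eqref{prob} has at least two solutions with $\al>0$ and one with $\al<0$. Moreover,
$\mathcal E(\sigma)$ is not monotone on $(0,1)$.
\end{theorem}

The first assertion is analogous to the multiplicity for mean field equations on thin
domains \cite{BDM}. We do not know whether Theorem \ref{thm2} holds on convex domains which
are not balanced, and we prove nothing for variable coefficients or in higher dimension.

\medskip

The main idea is to take as independent variables the direction $\theta$ of $-\nabla u$ and
the total pressure $P$, which is the classical $P$-function \cite{Sp}. The new unknown is the
position of the one-dimensional solution tangent to $u$. For every $f$, the resulting problem
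is monotone apart from the form $\int(\eta_\theta^2-\eta^2)\,d\theta$ on each level of $P$.
Wirtinger's inequality controls this form and takes the place of the moving planes.

These variables are global only if $u$ has a single critical point. For semi-stable solutions
this is proved in \cite{CC,DGM}. We need it for all solutions and, knowing no published
reference, we include a proof of this auxiliary fact. It adapts the L\'opez-Ros deformation
of minimal surfaces \cite{LR,Ros}, the correspondence of Traizet \cite{Tr}, and the
preservation of Alexandrov embeddedness for mean convex surfaces, as in \cite{HKS}.

\medskip

Section \ref{sec:set} introduces the hodograph variables and section \ref{sec:sym} proves
Theorem \ref{thm1}. Theorems \ref{thm2}, \ref{thm3} and \ref{thm4} are proved in section
\ref{sec:bif}. Section \ref{sec:axis} deals with the critical points, with the help of a
topological lemma given in the appendix.

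\section{\bf Hodograph set up}\label{sec:set}

Let $u$ solve \eqref{eq}. Unless $\lm$ is written, it is absorbed in $f$. Since $u$ is
superharmonic, it has no interior local minimum and $\nabla u\neq0$ on $\pa\om$. We set
$$
F(t)=\int_0^tf,\qquad q=|\nabla u|,\qquad P=\tfrac12q^2+F(u),
$$
and, where $q>0$,
$$
\nu=-\nabla u/q=(\cos\theta,\sin\theta),\qquad \tau=\nu^\perp=(-\sin\theta,\cos\theta).
$$
Let $t_*>0$ be the least critical value of $u$, and put
$$
E_*=F(t_*),\qquad A=\{x\in\om:u<t_*\}.
$$
Then $A$ is an annulus and $\{u\geq t\}$ is a closed disk for $0\leq t<t_*$.

We use the Hartman-Wintner theorem \cite{HW}: if $w\not\equiv0$ satisfies
$|\Delta w|\leq C(|w|+|\nabla w|)$ in a planar domain, then near each point, taken as origin,
$w=H_k+o(|x|^k)$ and $\nabla w=\nabla H_k+o(|x|^{k-1})$, where $H_k\neq0$ is a homogeneous
harmonic polynomial of degree $k$. In particular no directional derivative of $u$ vanishes on
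an open set, or vanishes with its gradient on an arc of $\pa\om$.

\begin{lemma}\label{lem:P}
In $\{q>0\}$ we have
\begin{equation}\label{conj}
\nabla P=q^2(\nabla\theta)^\perp .
\end{equation}
In $\om\cap\{q>0\}$ the function $P$ is $C^2$, has isolated critical points and has no local
extremum. It has no local maximum, relative to $\ov\om$, on $\pa\om$. Moreover, there is
$Z\in C^2(\ov\om;\R^2)$ such that $Z_E=Z-Ex$ satisfies, for every $E\in\R$,
\begin{equation}\label{Z}
DZ_E=(P-E)I-\nabla u\otimes\nabla u,\qquad \Delta Z_E=2f(u)\nabla u .
\end{equation}
\end{lemma}

\begin{proof}
We have $D^2u=-\nu\otimes\nabla q-q\,\tau\otimes\nabla\theta$. Its symmetry and its trace give
$q_\tau=q\theta_\nu$ and $q_\nu+q\theta_\tau=f(u)$, which is \eqref{conj}. Hence
${\rm div}(q^{-2}\nabla P)=0$. If $P$ were constant on an open set, so would be $\theta$, which
we have just excluded. On $\pa\om$ we have $P_\nu=-\kappa q^2\leq0$, where $\kappa$ is the
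curvature. The claims on $P$ follow from Schauder theory, \cite{HW}, the strong maximum
principle and Hopf's lemma. Finally, by the equation, the rows of the matrix in \eqref{Z} are
curl free and its divergence is $2f(u)\nabla u$.
\end{proof}

For $E\leq E_*$ we define
$$
q_E(t)=\sqrt{2[E-F(t)]_+},\qquad G_E=\int_{u}^{t_*}q_E(t)\,dt,\qquad \hat Z_E=Z_E+G_E\,\nu .
$$
For $E<E_*$ let $\omega_E=\{x\in\om:P>E\}$. This set contains $\{u\geq t\}$ for some $t<t_*$.
By Lemma \ref{lem:P} its boundary is
$$
\gamma_E=\{x\in\ov\om:P=E\}\cup\{x\in\pa\om:P\geq E\}.
$$
Note that $\gamma_E=\pa\om$ for $E\leq0$, and that $G_E>0$ on $\gamma_E$ for $E>0$. We call $E$
\emph{regular} if it is a regular value of both $P|_A$ and $P|_{\pa\om}$. Almost every $E$ is
regular.

\begin{proposition}\label{pro:K}
For every $E<E_*$ the map $\hat Z_E$ is a homeomorphism of $\gamma_E$ onto the boundary of a
convex body $K_E$, whose only outer normal at $\hat Z_E(x)$ is $\nu(x)$. The bodies $K_E$, and
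suitable parametrizations of the Jordan curves $\gamma_E$, depend continuously on $E$. For
regular $E$, along $\gamma_E$,
\begin{equation}\label{dZ}
d\hat Z_E=\big(G_E\,d\theta+(P-E)\,ds\big)\,\tau .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:P} each component of $\omega_E$ contains a critical point of $u$, so
$\omega_E$ is connected. Likewise each component of $\{P<E\}$ reaches $\pa\om$. Thus, for
regular $E$, $\gamma_E$ is a single piecewise $C^1$ Jordan curve. We orient it
counterclockwise.

The angle $\theta$ increases strictly on the arcs of $\gamma_E$ in $\om$, by \eqref{conj}, and
does not decrease on the arcs in $\pa\om$. Its total increment is $2\pi$, because $q>0$ between
$\gamma_E$ and $\pa\om$. By \eqref{Z},
$$
d\hat Z_E=(P-E)\,dx+(q-q_E(u))\,\nu\,du+G_E\,\tau\,d\theta .
$$
On the arcs in $\om$ we have $P=E$ and $q=q_E(u)$, and on the others $du=0$. This gives
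\eqref{dZ}, so the image is a simple convex curve with normal $\nu$. Its width is at least
$2\min_{\gamma_E}G_E$ in every direction.

If $E$ is not regular, then $E>0$, and we take regular $E_j\downarrow E$. Then
$\gamma_{E_j}\to\gamma_E$ in the Hausdorff distance. Hence $\hat Z_E(\gamma_E)$ bounds the
convex body $K_E=\lim K_{E_j}$, and $\nu(x)$ is an outer normal at $\hat Z_E(x)$.

Suppose that two points of $\gamma_E$ have the same image. Approximate them by points of
$\gamma_{E_j}$ and pull back the short arc of $\pa K_{E_j}$ between the images. In the limit
we get a non-trivial continuum in $\gamma_E$ on which $\hat Z_E$ is constant. By the above
computation it contains no point of $\om$ where $\nabla P\neq0$, hence no point of $\om$. So it
is an arc of $\pa\om$ on which $G_E\kappa+(P-E)=0$. Both terms being non-negative, the arc is a
segment on which $q$ is constant. Then $u_\tau$ vanishes there with its gradient, which is
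impossible.

Thus $\hat Z_E$ is a homeomorphism. The normal is unique because it has a continuous
selection. The set $\{(E,x):x\in\gamma_E\}$ is closed, so any limit of $\pa K_{E'}$ as
$E'\to E$ lies in $\pa K_E$. It equals $\pa K_E$, by the width bound if $E>0$ and trivially
otherwise. Finally we parametrize $\gamma_E$ through $\hat Z_E^{-1}$.
\end{proof}

The next result is proved in section \ref{sec:axis}, using only what precedes.

\begin{proposition}\label{pro:axis}
The solution $u$ has exactly one critical point, which is a non-degenerate maximum.
\end{proposition}

\section{\bf Symmetry}\label{sec:sym}

Let $x_0$ be the critical point and $M=u(x_0)$. Then $t_*=M$, $f(M)>0$, and $P<E_*$ in
$\ov\om\setminus\{x_0\}$. Moreover $\nabla P\neq0$ in $\om\setminus\{x_0\}$, since at a critical
point the level set of $P$ would have at least four branches.

Let $(\theta,E)$ range over the cylinder $\mathbb S^1\times(-\infty,E_*)$. By Proposition
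\ref{pro:K} and \eqref{conj}, the points of $\gamma_E$ with angle $\theta$ form either one point
or a segment of $\pa\om$. The latter occurs for at most countably many $\theta$. Let
$x(\theta,E)$ be any such point and set
$$
U=u(x),\qquad I_k=\int_0^Uq_E(t)^k\,dt,\qquad \xi=x\cdot\nu+I_{-1}.
$$
If $U>0$, then $q_E\geq q(x)>0$ on $[0,U]$. These functions do not depend on the choice of $x$
and are continuous on the cylinder. The map $(\theta,P)$ is a diffeomorphism of
$\om\setminus\{x_0\}$ onto $\{U>0\}$. Geometrically, the one-dimensional solution tangent to $u$
at $x$ vanishes on the line $\{y\cdot\nu=\xi\}$.

Let $m_E$ be the image under $\theta$ of the measure $[P-E]_+ds$ on $\pa\om$. It is carried by
$\{U(\cdot,E)=0\}$. We put $\varrho_E=m_E-I_1\,d\theta$.

\begin{lemma}\label{lem:sys}
The map $E\mapsto\xi(\cdot,E)$ is continuous into $H^1(\mathbb S^1)$, with
$\xi_\theta=x\cdot\tau$ a.e., and
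\begin{equation}\label{sys}
\pa_E\xi=-I_{-3}\ \mbox{ in }C(\mathbb S^1),\qquad
\pa_E\varrho_E=-(\xi+\xi_{\theta\theta})\ \mbox{ in }H^{-1}(\mathbb S^1).
\end{equation}
\end{lemma}

\begin{proof}
We use $\nu\cdot dx=-du/q$. Along a regular $\gamma_E$ this gives
$d\xi=x\cdot\tau\,d\theta$. For all but countably many $\theta$, the point $x(\theta,E)$ is
continuous in $E$, so the first claim follows for every $E$ by dominated convergence.

For such a $\theta$, the point $x(\theta,E)$ is a fixed $\beta\in\pa\om$ while
$E\leq P(\beta)$. For larger $E$ it moves in $\om$ in a $C^1$ way, with $q=q_E(U)$. Let
$H=Z_E(x)\cdot\nu-I_1$. In both ranges
$$
\pa_E\xi=-\frac{U_E}q+\frac{U_E}q-I_{-3},\qquad
\pa_EH=qU_E-x\cdot\nu-qU_E-I_{-1}=-\xi .
$$
In integrated form these identities extend to all $\theta$. Now $H+\int_0^Mq_E$ is the support
function of $K_E$, so \eqref{dZ} reads $H+H_{\theta\theta}=\varrho_E$. This holds for regular
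$E$, hence for all $E$.
\end{proof}

The system \eqref{sys} gives a uniqueness principle valid on every convex domain.

\begin{proposition}\label{pro:uni}
Let $u,\tilde u$ solve \eqref{eq} with the same $\om$, $\lm f$ and maximum. If
$\int\xi\,d\theta=\int\tilde\xi\,d\theta$ for every $E<E_*$, then $u=\tilde u$.
\end{proposition}

\begin{proof}
Let $\eta=\xi-\tilde\xi$ and $B(E)=\int\eta\,d(\varrho_E-\tilde\varrho_E)$. By Lemma
\ref{lem:sys}, and since $I_{-3}$ vanishes $m_E$-a.e.,
\begin{align*}
B'(E)={}&\int(\eta_\theta^2-\eta^2)\,d\theta
+\int(I_{-3}-\tilde I_{-3})(I_1-\tilde I_1)\,d\theta\\
&+\int\tilde I_{-3}\,dm_E+\int I_{-3}\,d\tilde m_E .
\end{align*}
All four terms are non-negative: the first by Wirtinger's inequality, and the second because
both factors have the sign of $U-\tilde U$.

For $E\leq0$ both $\xi$ and $\tilde\xi$ equal the support function of $\om$, so $B=0$. As
$E\to E_*$, the measures $m_E,\tilde m_E$ eventually vanish and $I_1-\tilde I_1\to0$
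uniformly, while $\eta$ stays bounded because $f(M)>0$. Hence $B\to0$.

Therefore $B'\equiv0$, which forces $U=\tilde U$. Then $\pa_E\eta=0$ and $\eta\equiv0$. It
follows that $x$ and $\tilde x$ have the same components along $\nu$ and $\tau$ almost
everywhere on the cylinder. So $u=\tilde u$ on a dense set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put the origin at the centroid of $\om$. An isometry $T$ of $\om$ is then linear, and it acts
on $\mathbb S^1$ preserving the measure. For the solution $\tilde u=u\circ T$ we have
$\tilde\xi(\theta,E)=\xi(T\theta,E)$, so Proposition \ref{pro:uni} applies.
\end{proof}

\section{\bf Bifurcation diagram}\label{sec:bif}

In this section $\om$ is balanced. By Theorem \ref{thm1} and Proposition \ref{pro:axis}, every
solution is $\mathcal R$-invariant and attains its maximum at $x_0=0$.

\subsection{\bf Spectral estimate}
Let $Q(\chi)=\int_\om(|\nabla\chi|^2-f'(u)\chi^2)$. Let $\chi$ be Lipschitz and vanish on
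$\pa\om\cup\{0\}$, and write $\chi=q\eta$, so that $\eta$ is bounded. We view $\eta$ as a
continuous function on the cylinder, equal to zero on $\{U=0\}$. Differentiating the equation
gives $\Delta q+f'(u)q=q|\nabla\theta|^2$ away from $0$. We integrate by parts and use
\eqref{conj}, which gives $d\theta\,dP=q^2|\nabla\theta|^2dx$. We obtain
\begin{equation}\label{Q}
Q(\chi)=\int_\om q^2\big(|\nabla\eta|^2-\eta^2|\nabla\theta|^2\big)
=\iint\big(\eta_\theta^2-\eta^2+q^4\eta_E^2\big)\,d\theta\,dE .
\end{equation}
Consequently,
\begin{equation}\label{rigid}
Q(\chi)=0\ \mbox{ and }\ \int(\eta_\theta^2-\eta^2)\,d\theta\geq0\ \mbox{ for a.e. }E
\quad\Longrightarrow\quad\chi\equiv0 .
\end{equation}

\begin{lemma}\label{lem:lin}
Let $\phi\in C^1(\ov\om)$ be a weak solution of $\Delta\phi+f'(u)\phi=0$.
\begin{itemize}
\item[(a)] If $\phi=0$ on $\pa\om$, then $\phi$ is $\mathcal R$-invariant.
\item[(b)] If $\phi$ is $\mathcal R$-invariant, $\phi(0)=0$ and $\phi$ does not change sign on
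$\pa\om$, then $\phi\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $\chi=\phi-\phi\circ\mathcal R$ the function $\eta$ has zero mean for each $E$, so
\eqref{rigid} applies.

(b) Suppose $\phi\not\equiv0$. By \cite{HW}, $\phi$ changes sign on $\gamma_E$ for $E$ close to
$E_*$. It does not change sign on $\gamma_0=\pa\om$. Let $E_1$ be the largest level on which it
does not, and assume, replacing $\phi$ by $-\phi$ if needed, that $\phi\leq0$ on
$\gamma_{E_1}$.

Let $\chi=[\phi]_+$ in $\omega_{E_1}$ and $\chi=0$ elsewhere. Then $\chi\not\equiv0$ and
$Q(\chi)=0$. For every $E$ the function $\eta(\cdot,E)$ has a zero and has period
$2\pi/n\leq\pi$. The first Dirichlet eigenvalue of an interval of that length is at least $1$.
This contradicts \eqref{rigid}.
\end{proof}

\subsection{\bf Uniqueness of solutions}

\begin{proof}[Proof of Theorem \ref{thm2}]
We now write $\lm$ explicitly. Suppose that an invariant $v\in C^1(\ov\om)$ and $\ell\in\R$
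satisfy
\begin{equation}\label{lin}
-\Delta v-\lm f'(u)v=\ell f(u),\qquad v(0)=0 .
\end{equation}
Then $\phi=v-\frac\ell{2\lm}\,x\cdot\nabla u$ is invariant, solves the homogeneous equation
and vanishes at $0$. On $\pa\om$,
\begin{equation}\label{bdry}
\phi=v+\frac\ell{2\lm}\,q\;x\cdot\nu,\qquad q\;x\cdot\nu>0 .
\end{equation}
If $v=0$ on $\pa\om$, Lemma \ref{lem:lin}(b) gives $\phi=0$, so $\ell=0$ and $v=0$. Consider
the map
$$
(\lm,u)\mapsto(-\Delta u-\lm f(u),\,u(0))
$$
from $\R\times(W^{2,4}\cap H^1_0)$ to $L^4\times\R$, restricted to invariant functions, with $f$
extended to $\R$ in any $C^1$ way. At every solution its differential is Fredholm of index
zero and injective, hence invertible. Solutions given by the implicit function theorem are
positive, since $u>0$ in $\om$ and $q>0$ on $\pa\om$.

\smallskip

1. If $f(M)=0$ there is no solution, by Proposition \ref{pro:axis}. Let $f(M)>0$, and consider
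the solutions with maximum $M$ for the profiles $f_s=(1-s)f+s$, $s\in[0,1]$.

Comparison with the torsion function bounds $\lm$ away from zero. If $\lm\to+\infty$ along a
sequence, then $u(x/\sqrt\lm)$ subconverges in $C^2_{loc}(\R^2)$ to a bounded superharmonic
function. This must be the constant $M$, which is impossible since $f_s(M)>0$.

Thus the set of triples $(s,\lm,u)$ is compact, and it projects on $[0,1]$ as a local
homeomorphism. For $s=1$ it consists of one point, so the same holds for $s=0$. The $C^1$
dependence on $M$, or on any parameter entering $f$ in a $C^1$ way, follows from the implicit
function theorem.

\smallskip

2. By Lemma \ref{lem:lin}, a non-trivial element $\phi$ of the kernel is invariant and can be
normalized by $\phi(0)=1$. Then $(0,\phi)$ and $(\lm_\om'(M),\pa_Mu_M)$ have the same image
under the differential, so they are equal. Conversely, if $\lm'_\om(M)=0$ then $\pa_Mu_M$ lies
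in the kernel.

\smallskip

3. Convex combinations of the gauges of $\om$ and $\om'$ define a smooth increasing family of
balanced domains $\om_s$. Their normal velocity $V$ satisfies $V\geq0$ and $V\not\equiv0$.
After pulling back to $\om$, the solution with maximum $M$ is $C^1$ in $s$. Its shape
derivative $v$ satisfies \eqref{lin} with $\ell=\frac d{ds}\lm_{\om_s}(M)$, and $v=qV$ on the
boundary. If $\ell\geq0$, the boundary values \eqref{bdry} are non-negative and not identically
zero, against Lemma \ref{lem:lin}(b). Hence $\ell<0$. The last claim follows by scaling.
\end{proof}

\subsection{\bf Qualitative behavior}

\begin{proof}[Proof of Theorem \ref{thm3}]
Given a solution, let $m=\al+\lm\max\psi$. The constraint gives $m\geq1$ and $\al\leq1$. The
function $w=\psi/\max\psi$ satisfies
$$
-\Delta w=\mu\,[1-\sigma+\sigma w]_+^p,\qquad \max w=1,\qquad \mu=m^p/\max\psi .
$$
By Theorem \ref{thm2} this problem has exactly one solution $(\mu,w)$ for each $\sigma\geq0$,
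and it is $C^1$ in $\sigma$. Conversely, $(\mu,w)$ comes from exactly one solution of
\eqref{prob}, namely
$$
m^{-p}=\int_\om[1-\sigma+\sigma w]_+^p,\quad \psi=\frac{m^p}\mu w,\quad
\al=(1-\sigma)m,\quad \lm=\sigma\mu m^{1-p}.
$$
Since $\|\Delta\psi\|_{L^1}=1$, $\psi$ is bounded in $L^{2p}$. If $\lm$ stays bounded, then
$\Delta\psi$ is bounded in $L^2$, and so $\sigma\leq\lm\max\psi$ is bounded. Hence
$\lm\to+\infty$ as $\sigma\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $\Lambda(\om)$ be the minimum of $\|\nabla w\|_2^2/\|w\|_{p+1}^2$ on $H^1_0(\om)$. At
$\sigma=1$, the function $u=\lm\psi$ solves $-\Delta u=\lm u^p$. By uniqueness it is a
minimizer. Since $\int u^{p+1}\geq(\int u^p)^{(p+1)/p}=1$, we get
\begin{equation}\label{small}
\lm(1)\leq\lm(1)\Big(\int_\om u^{p+1}\Big)^{\frac{p-1}{p+1}}=\Lambda(\om)\leq\Lambda(B_\eps)
=C_p\,\eps^{-\frac4{p+1}} .
\end{equation}

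For $0<\sigma<1$, the change of variables $v=\lm\psi/\al$, $k=\eps^2\lm\al^{p-1}$ is a
bijection onto the positive solutions of
\begin{equation}\label{gel}
-\eps^2\Delta v=k(1+v)^p\ \mbox{ in }\om,\qquad v=0\ \mbox{ on }\pa\om .
\end{equation}
Here $\al^{-p}=\int(1+v)^p$ and $\max v=\sigma/(1-\sigma)$. Note that $k\to0$ both as
$\sigma\to0$ and as $\sigma\to1$.

Let the minor axis be the $x_2$-axis. Then $1-x_2^2/\eps^2$ is a supersolution for
$k=k_0:=2^{1-p}$. So $k=k_0$ at some $\sigma_0\in(0,1)$, and $\lm(\sigma_0)\geq k_0\eps^{-2}$.
Together with \eqref{small} and Theorem \ref{thm3}, this shows that each $\lm$ in the stated
range is attained in $(0,\sigma_0)$, in $(\sigma_0,1)$ and in $(1,+\infty)$.

\smallskip

We turn to the energy. Fix $k\in(0,k_0)$, let $v_\eps$ be any solutions of \eqref{gel}, and let
$\eps\to0$. By Theorem \ref{thm2}, $k\leq\lm_\D(\max v_\eps)$. Also $\lm_\D(M)\to0$ as
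$M\to+\infty$, by the previous paragraph applied to a disk. So $v_\eps$ is bounded, and
$P\leq E_*$ gives $|\nabla v_\eps|\leq C/\eps$.

The functions $V_\eps(s,y)=v_\eps(s/(\pi\eps),\eps y)$ solve
$$
-V_{yy}-\pi^2\eps^4V_{ss}=k(1+V)^p\quad\mbox{in }\D .
$$
They are uniformly Lipschitz in $y$, and $s\,\pa_sV_\eps<0$ for $s\neq0$ by \cite{GNN}. So a
subsequence converges a.e. to a function $V$ which, on almost every vertical chord, solves
$-V_{yy}=k(1+V)^p$ with zero boundary values. In each half disk $|\pa_sV_\eps|$ is a positive
solution of the linearized equation. In the limit, $V$ is semi-stable on almost every chord.
By strict convexity of $(1+V)^p$ it is the minimal solution there, as one sees by testing with
the difference. Writing $\langle\cdot\rangle$ for the average on $\D$, we conclude that
$$
\frac{\mathcal E}{\eps^2}
=\frac{\langle V_\eps(1+V_\eps)^p\rangle}{2k\langle(1+V_\eps)^p\rangle^2}
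\longrightarrow e(k):=\frac{\langle V(1+V)^p\rangle}{2k\langle(1+V)^p\rangle^2},
$$
whichever solutions were chosen. With $T=(1-s^2-y^2)/2$, expanding the minimal solution in $k$
gives
$$
e(k)=\tfrac12\langle T\rangle+pk\big(\langle T^2\rangle-\langle T\rangle^2\big)+O(k^2).
$$
So $e(k_1)<e(k_2)$ for some $k_1<k_2<k_0$. As $\sigma$ runs over $(0,1)$, $k$ takes the values
$k_1,k_2,k_1$ in this order. For small $\eps$ the middle energy exceeds the other two.
\end{proof}

\section{\bf The magnetic axis}\label{sec:axis}

We prove Proposition \ref{pro:axis}. Let $\Sigma$ be the set of critical points at level $t_*$.
The sets $\{u>t\}$, $t<t_*$, are connected and contain all critical points. So if $\Sigma$
contains a non-degenerate maximum, this is the only critical point. \emph{Throughout this
section we assume, by contradiction, that $\Sigma$ contains no such point.}

We map the level curves $\Gamma_t=\{u=t\}$ by $Z_E$, with $E$ slightly below $F(t)$, and span
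the images by immersed disks. The convexity of $K_E$ prevents these disks from pinching,
whereas $\Sigma$ forces them to pinch as $t\to t_*$.

\subsection{\bf The lowest critical level}

\begin{lemma}\label{lem:loc}
We have
\begin{equation}\label{loj}
\int_0^{t_*}\frac{dt}{\min_{\Gamma_t}q}<+\infty .
\end{equation}
Moreover, there are $x_0\in\Sigma$, an open neighborhood $O\Subset\om$ of $x_0$ with
$\pa O\cap\Sigma=\emptyset$, and a set $V$, open and closed in $O\cap A$, with two properties:
$P>E_*$ on $\ov V\cap A$, and each of $V$ and $(O\cap A)\setminus V$ contains an open segment
ending at $x_0$.
\end{lemma}

\begin{proof}
We examine each point of $\Sigma$, taken as origin. Let $f_*=f(t_*)$.

If $f_*=0$, then $u-t_*$ has a harmonic leading term of degree $k\geq2$. Hence
$q\asymp|x|^{k-1}$ and $P-E_*\asymp|x|^{2k-2}$. If $f_*>0$ and the point is a non-degenerate
saddle, the same holds with $k=2$, because $P-E_*=-\frac12\det D^2u(0)|x|^2+o(|x|^2)$. In both
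cases $q\geq c|u-t_*|^{1-1/k}$. We can take for $O$ a small disk, and for $V$ the part of
$O\cap A$ between two rays in consecutive positive sectors of the leading term.

\smallskip

It remains to treat a degenerate point, where $D^2u(0)={\rm diag}(0,-f_*)$ with $f_*>0$.
Subtract from $u$ the solution which depends only on $x_2$ and has its maximum $t_*$ at $0$.
The difference has a harmonic leading term $H$ of degree $k\geq3$, and
$$
P-E_*=f_*(H-x_2\pa_2H)+o(|x|^k).
$$
The polynomial on the right is not zero and has zero mean on circles. So $P-E_*$ takes both
signs in $A$, arbitrarily close to $0$. In particular $\{P=E_*\}\cap A$ contains a regular arc.

As $E\uparrow E_*$ the curves $\gamma_E$ converge to the boundary of $\{P\geq E_*\}$, and so
$K_E$ converges to a convex set $K_*$. This set has interior points, since $\hat Z_{E_*}$ maps
the above arc onto a strictly convex arc. If $x_j\to0$, $P(x_j)<E_*$ and $\nu(x_j)\to e$, then
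$e$ is an outer normal of $K_*$ at $Z_{E_*}(0)$. Therefore
\begin{equation}\label{anti}
\mbox{$e$ and $-e$ cannot both arise in this way.}
\end{equation}

Near $0$ the ridge $\{\pa_2u=0\}$ is a $C^1$ graph $x_2=\varphi(x_1)$. Let
$m(x_1)=u(x_1,\varphi(x_1))$ and $d=x_2-\varphi(x_1)$. Then $m=t_*+o(x_1^2)$ and
$$
\nabla u=(m',-f_*d)+o(d),\qquad P=F(m)+\tfrac12m'^2+o(m'^2+d^2).
$$
Suppose that $m<t_*$ at points arbitrarily close to $0$. Since $m'\neq0$ where $m<t_*$, this
holds on a whole interval ending at $0$. The mean value theorem applied to $\sqrt{t_*-m}$ gives
points $x_1\to0$ with $m'^2=o(t_*-m)$. Taking $d=\pm\sqrt{t_*-m}$ we contradict \eqref{anti}.

Hence $m\geq t_*$ near $0$, and $t_*-u\leq Cd^2\leq Cq^2$. By compactness this completes the
proof of \eqref{loj}. Moreover, $P<E_*$ now forces $m'=o(d)$, so that
$\nu\to(0,{\rm sign}\,d)$. By \eqref{anti}, the set $\{P<E_*\}$ accumulates at $0$ from exactly
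one side of the ridge.

Let $\Sigma_0$ be the component of $\Sigma$ containing $0$. It consists of degenerate points
and lies locally in the ridge. It is not a closed curve, since $u<t_*$ on both sides of it,
while $u\geq t_*$ inside any closed curve on which $u=t_*$. So it is a point or an arc, and by
connectedness the side of accumulation is the same along it. Prolong $\Sigma_0$ slightly along
the ridge at both ends. Choose a thin neighborhood $O$ of $\Sigma_0$, cut in two by this curve,
with $\pa O\cap\Sigma=\emptyset$. On one half we have $P\geq E_*$, and we let $V$ be its
intersection with $A$. After shrinking $O$, the inequality is strict on $\ov V\cap A$ by Lemma
\ref{lem:P}.
\end{proof}

\subsection{\bf A sense-preserving filling}
For $0\leq t<t_*$ let
$$
E(t)=F(t)-\tfrac14\Big(1-\frac t{t_*}\Big)\min_{\{u\leq t\}}q^2 .
$$
This function is continuous and strictly increasing, with $E(0)<0$ and $E(t)\to E_*$. For
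$E=E(t)$,
\begin{equation}\label{signs}
F(u)>E\ \mbox{ on }\{u\geq t\},\qquad P-E-q^2<0\ \mbox{ on }\{u\leq t\}.
\end{equation}
Let $D_t$ be the complement of $\{u>t\}$ in $\R^2\cup\{\infty\}$. We identify $\{u\geq t\}$
with $\ov\D$ by orientation preserving diffeomorphisms. We identify $D_t$ with $\ov\D$ by
homeomorphisms which agree with these on $\Gamma_t$, and therefore reverse the orientation.
Both identifications are chosen continuously in $t$.

A continuous map $Y:\ov\D\to\R^2$ is \emph{sense-preserving} if $\deg(Y,\mathcal V,y)\geq0$ for
all open $\mathcal V\subset\D$ and $y\notin Y(\pa\mathcal V)$. This property passes to uniform
limits.

\begin{lemma}\label{lem:Y}
There is a continuous family of sense-preserving maps $Y_t:D_t\to\R^2$ such that, with
$E=E(t)$,
\begin{equation}\label{YZ}
|Y_t-Z_E|\leq G_E\quad\mbox{on }D_t\cap\ov{\omega_E}.
\end{equation}
In particular $Y_t=Z_E$ at the points of $D_t\cap\ov\om$ where $F(u)\geq E$.
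\end{lemma}

\begin{proof}
Let $h$ be the support function of $K_E$, and let $b(y)=\max_{|e|=1}(y\cdot e-h(e))$ be the
signed distance from $\pa K_E$. Since $b$ is convex, for $z\in\R^2$ and $R\geq0$ there is a
unique $y=\Pi(z,R)$ with $z\in y+R\,\pa b(y)$. It is continuous in $(t,z,R)$, and $|y-z|\leq R$.

We set $Y_t=\Pi(z,R)$, with $z$ and $R$ defined as follows. On $\ov{\omega_E}$ we take
$(z,R)=(Z_E,G_E)$. Let $\Theta$ be the normalized conformal map of $\ov\D$ onto the complement
of $\omega_E$, with $\Theta(0)=\infty$. It is continuous in $t$ by Proposition \ref{pro:K} and
Rad\'o's theorem \cite[Chapter 2]{Po}: normalized Riemann maps converge uniformly on $\ov\D$
when the boundary Jordan curves converge uniformly. At the point $\Theta(re^{i\vartheta})$,
writing $\beta=\Theta(e^{i\vartheta})\in\gamma_E$, we take
$$
z=\min(1,2r)\,Z_E(\beta),\qquad R=r\,G_E(\beta)+(1-r)N .
$$
The constant $N$ is chosen so that $N>G_E$ and $N>2(b(z)-\min b)$ throughout.

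It suffices to check the sign of the degree for regular $E$ and for almost every $y$. So we
assume that $y\notin Y_t(\gamma_E)$ and that $b$ is differentiable at $y$, and we put
$e=\nabla b(y)$. The fields $Y_t-y$ and $z-Re-y$ have the same zeros, and the monotonicity of
$\pa b$ gives
$$
(z-Re-y)\cdot(Y_t-y)\geq|Y_t-y|^2 .
$$
Hence they have the same degree. We show that each zero of $z-Re-y$ has index $-1$ in the
orientation of the plane.

In $\omega_E\cap D_t$, \eqref{Z} gives
$$
\det D(Z_E-G_Ee)=(P-E)\big(P-E-q^2-q\,q_E(u)\,\nu\cdot e\big).
$$
Where $q_E(u)=0$ this is negative by \eqref{signs}. Elsewhere the second factor is at most
$-\frac12(q-q_E(u))^2$, which is negative because $P>E$.

At a zero outside $\ov{\omega_E}$ we have $b(z)=b(y)+R$. So $R<N/2$, and then $r>1/2$ and
$z=Z_E(\beta)$. Write $G,\nu,\hat Z$ for the values at $\beta$, and note that $R>G$. At the
point $y'=y+(R-G)e=\hat Z-G(\nu+e)$ the maximum defining $b$ is attained at $e$. Therefore
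$$
\hat Z\cdot e-h(e)-G(1+\nu\cdot e)=b(y')\geq y'\cdot\nu-h(\nu)=-G(1+\nu\cdot e).
$$
So $e$ is an outer normal at $\hat Z$, that is, $e=\nu$. Then $y=\hat Z-(G+R)\nu$, and $K_E$
contains a disk of radius $G+R>G$ tangent at $\hat Z$. By \eqref{dZ} the radius of curvature of
$\pa K_E$ is $G_E$ along the closure of $\gamma_E\cap\om$. Hence $\beta$ lies in an open arc of
$\pa\om$ on which $P>E$. There $Z_E(\beta)-Re$ moves along $\tau$ as $\beta$ moves
counterclockwise, and along $-\nu$ as we move away from $\om$. The index is again $-1$.
\end{proof}

\subsection{\bf The deformation}
For $-1\leq s<t_*$ and $t=[s]_+$ let
$$
W_s=\{(x,h)\in\ov\om\times\R:u(x)\geq t+h^2\},\qquad S_s=\pa W_s .
$$
We identify these bodies with each other by diffeomorphisms which are continuous in $s$ and
commute with $h\mapsto-h$. Define $X_s:S_s\to\R^3$ by $X_s(x,h)=(z_s(x),h)$, where
$$
z_s=(1+s)Z_{E(0)}-sx\quad(s\leq0),\qquad z_s=Z_{E(s)}\quad(s\geq0).
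$$
Thus $X_{-1}$ is the identity. For $s>-1$, $z_s$ is a positive multiple of some $Z_E$ with
$E<F(t)$. By \eqref{Z}, $X_s$ is a $C^2$ immersion.

Up to a change of coordinates, these surfaces are mean convex. On $\{h>0\}$ we use the
coordinates $(Z_E,\zeta)$, where $\zeta=\zeta(u)$ and $\zeta'=c:=\sqrt{2(F-E)}$. By \eqref{Z},
the map $x\mapsto(Z_E,\zeta)$ is conformal with factor $\frac12(c^2+q^2)$, its oriented normal
is along $(-2c\nabla u,c^2-q^2)$, and
\begin{equation}\label{H}
\Delta(Z_E,\zeta)=-\frac{f(u)}c\,(-2c\nabla u,\;c^2-q^2).
\end{equation}
Since $f\geq0$, the mean curvature vector points inward or vanishes.

A \emph{filling} of $X_s$ is an orientation preserving $C^1$ immersion $\pi:W_s\to\R^3$ which
extends $X_s$ and commutes with $h\mapsto-h$. Its restriction $\pi^0$ to $\{h=0\}$ is an
orientation preserving immersion of the disk $\{u\geq t\}$ into $\R^2$.

\begin{lemma}\label{lem:fill}
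There are fillings $\pi_s$ of $X_s$, $-1\leq s<t_*$, which depend continuously on $s$ in $C^1$.
\end{lemma}

\begin{proof}
Fix $\bar s<t_*$. For $s\leq\bar s$ the surfaces $X_s$ have uniformly bounded curvature. Choose
$\rho>0$ so that their intrinsic disks of radius $100\rho$ are graphs of slope at most $1/100$
with curvature at most $1/(100\rho)$. Given a filling, equip $W_s$ with the induced flat
metric. Let $\delta\leq\rho$ be the supremum of the widths for which the inward normal collar
of $S_s$ is embedded in $W_s$.

Extend $X_{s'}-X_s$ along the normals, cut it off inside the collar and add it to $\pi_s$. This
continues the family by a step which is bounded below in terms of $\delta$. We start from the
identity at $s=-1$ and repeat. If we never reach $\bar s$, we obtain $s_j\uparrow s\leq\bar s$
with $\delta_j\to0$.

Attach to $W_{s_j}$ an abstract outward collar of width $\rho$. In the resulting flat manifold,
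the balls of radius $\rho/2$ centered in $W_{s_j}$ are Euclidean. Let $d_j$ be its distance.
Along a subsequence $d_j$ converges uniformly on $S_s\times S_s$. Let $\mathcal C$ be the set of
pairs $a\neq a'$ in $S_s$ with $d_j(a,a')\to0$. Such points have the same image under $X_s$, so
they are far apart on $S_s$. Thus $\mathcal C$ is compact, and it is not empty because
$\delta_j\to0$.

Let $(a,a')\in\mathcal C$. The outward collars over small disks around $a$ and $a'$ are disjoint
inside one Euclidean ball. In the limit the two sheets are therefore tangent, their outer
normals are opposite, and each lies weakly on the inner side of the other.

Choose the pair with the least $|h|$. If $h\neq0$, \eqref{H} and the strong maximum principle
show that the sheets coincide locally. Nearby matching points then form pairs of $\mathcal C$.
Since $u$ has no local minimum, some of them have smaller $|h|$, a contradiction. Hence $h=0$.
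This also gives $s>0$, because $z_s$ is injective on $\pa\om$ for $s\leq0$, by Proposition
\ref{pro:K}.

The inward normal at $a$ is horizontal. In $W_{s_j}$ it first returns to the boundary after a
length tending to zero, at a point $a_j$ which stays away from $a$ on $\Gamma_{s_j}$. This
chord lies in the disk $\{h=0\}$. We apply Lemma \ref{lem:top} to $\pi^0_t$ and $Y_t$,
$0\leq t\leq s_j$. It yields a continuum in $D_{s_j}$, joining $a$ to $a_j$, whose image under
$Y_{s_j}$ has diameter tending to zero. But on a fixed neighborhood of $\Gamma_s$ we have
$Y_{s_j}=Z_{E(s_j)}$, and these maps are uniformly locally injective by \eqref{signs}. This is
a contradiction.
\end{proof}

\subsection{\bf Conclusion}

\begin{proof}[Proof of Proposition \ref{pro:axis}]
Let $x_0,O,V$ be as in Lemma \ref{lem:loc}, and let $y_0=Z_{E_*}(x_0)$.

\smallskip

\emph{Step 1: the disks pinch.} Fix $t$ close to $t_*$ and let $E=E(t)$. On the upper half of
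$W_t$ write $\pi_t=(y,\sqrt{w-t})$, so that $w=u$ on $S_t$. Since $DZ_E(x_0)=(E_*-E)I$, near the
point above $x_0$ the map $\pi_t$ identifies $W_t$ with the region below the graph $X_t$.

Take $t'\in(t,t_*)$ very close to $t_*$. Follow the two segments of Lemma \ref{lem:loc} from
$x_0$ until $u$ first equals $t'$. Projecting this path vertically, we get a path in
$W_t\cap\{w=t'\}$ whose ends lie on $S_t$, over $V$ and over $O\setminus V$.

The lift of $-\nabla u/q^2$ to $S_t$ satisfies $dw=-1$, and by \eqref{Z} its horizontal speed is
at most $C/q$, with $C$ independent of $t$. By a partition of unity it extends to a vector
field on $\{t<w<t_*\}$ which is tangent to $S_t$, satisfies $dw=-1$, and has horizontal speed
at most $2C/\min_{\Gamma_w}q$. Its flow carries our path down to the disk $\{h=0\}$. By
\eqref{loj}, as $t\to t_*$ the resulting paths have images shrinking to $y_0$. Their ends
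$a_t\in V$ and $a_t'\in O\setminus V$ lie on $\Gamma_t$ and tend to $x_0$.

\smallskip

\emph{Step 2: passage to the limit.} By Lemma \ref{lem:top}, $a_t$ and $a_t'$ are joined by a
continuum in $D_t$ whose image under $Y_t$ shrinks to $y_0$. It has a subcontinuum in
$\ov V\cap D_t\subset\omega_{E(t)}$ joining $a_t$ to $\pa O$. Write $Z_*=Z_{E_*}$ and
$G=G_{E_*}$. Passing to the limit in \eqref{YZ}, we find a continuum in $\ov V$, joining $x_0$
to $\pa O$, on which
$$
\Phi:=|Z_*-y_0|-G\leq0 .
$$
Let $\Xi$ be the component of $\{x\in\ov V:\Phi\leq0\}$ which contains it.

\smallskip

\emph{Step 3: contradiction.} On $\ov V\setminus\Sigma$ we have $P>E_*$, that is,
$q>\bar q:=q_{E_*}(u)$. There $DZ_*$ has the eigenvalue $P-E_*$ along $\tau$ and
$-\frac12(q^2+\bar q^2)$ along $\nu$. So $Z_*$ is a local diffeomorphism, and in the
coordinates $Z_*$ the gradient of $G$ has length
\begin{equation}\label{lip}
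\frac{2q\bar q}{q^2+\bar q^2}<1 .
\end{equation}
In particular, a point outside $\Sigma$ with $\Phi\leq0$ and $G=0$ is isolated in
$\{\Phi\leq0\}$, and so does not belong to $\Xi$. Hence $G\geq g_0>0$ on the non-empty set
$\Xi\cap\pa O$. Since $G(x_0)=0$, the continuum $\Xi$ contains a connected set $\Xi'$ on which
$0<G<g_0/2$ and $\inf G=0$.

For $x\in\Xi'$, lift by $Z_*$ the segment from $Z_*(x)$ to $y_0$, whose length is at most
$G(x)$. By \eqref{lip}, $\Phi$ decreases strictly along the lift, and $-\Phi\leq G\leq2G(x)$.
So the lift stays in $\Xi$, away from $\pa O$ and from $\{u=t_*\}$. It ends at a point
$x_1\in V$ with
$$
Z_*(x_1)=y_0,\qquad 0<G(x_1)\leq2G(x).
$$
The point $x_1$ depends continuously on $x$ and ranges over a discrete set, so it is constant
on $\Xi'$. This contradicts $\inf_{\Xi'}G=0$.
\end{proof}

\section*{Appendix}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

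A closed curve may bound several immersed disks. The following lemma shows that a continuous
family of such disks stays tied to a continuous family of sense-preserving maps.

\begin{lemma}\label{lem:top}
For $0\leq s\leq1$ let $\pi_s:\ov\D\to\R^2$ be orientation preserving immersions, continuous in
$C^1$, with $\pi_0$ injective on $\pa\D$. Let $Y_s$ be a continuous family of sense-preserving
maps with $Y_s=\pi_s$ on $\pa\D$. Then for every $s$ and every continuum $C\subset\ov\D$ there
is a continuum $C'\subset\ov\D$ such that $C\cap\pa\D\subset C'$ and $Y_s(C')=\pi_s(C)$.
\end{lemma}

\begin{proof}
By degree theory $\pi_0$ is injective. Extend the $\pi_s$ as immersions to the closure of a
slightly larger disk $\D'$, keeping $\pi_0$ injective. Set $Y_s=\pi_s$ outside $\ov\D$ and let
$\mathcal N=\D'\setminus\ov\D$. The maps $Y_s$ are still sense-preserving. We omit $s$ when it
is fixed.

Suppose $\deg(Y,\mathcal V,y)=1$. Since the degree is additive and non-negative, exactly one
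component of $Y^{-1}(y)\cap\mathcal V$ has the property that all its admissible neighborhoods in
$\mathcal V$ have degree one. We denote it by $[\mathcal V,y]$. It is upper semicontinuous in
$y$. Both conditions $[\mathcal V,y]=[\mathcal V',y]$ and $[\mathcal V,y]\neq[\mathcal V',y]$
are open in $y$, because they mean that the degree on $\mathcal V\cap\mathcal V'$ is $1$ or $0$
respectively.

We call $s$ \emph{good} if there is an assignment $a\mapsto L(a)$, $a\in\D'$, which is locally
of the form $[\mathcal V,\pi(a)]$ and satisfies $L(a)=\{a\}$ on $\mathcal N$. The value $s=0$ is
good, with $\mathcal V=\D'$. Let $s$ be good.

\smallskip

(i) \emph{$L(\ov\D)\subset\ov\D$.} If $L(a)$ meets $\mathcal N$, then near $a$ the map $L$ is
single-valued and open, being $\pi$ followed by a local inverse of $\pi$. Also $a\in L(a)$ for
$a\in\pa\D$. So the maximum of $|x|$ on the compact set $L(\ov\D)$ cannot exceed $1$. In
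particular $C'=L(C)$ has the required properties, and it remains to show that every $s$ is
good.

\smallskip

(ii) \emph{$L$ is injective.} Suppose $L(a)=L(a')$. Lift a ray from $\pi(a)$ through $a$ and
through $a'$, until one of the lifts enters $\mathcal N$. The values of $L$ remain equal, so by
(i) both lifts are then in $\mathcal N$, and they coincide. Hence $a=a'$.

For $y\notin\pi(\pa\D')$ we have $\deg(Y,\D',y)=\#\pi^{-1}(y)$. So the sets $L(a)$ account for
the whole degree:
\begin{equation}\tag{A.1}\label{count}
\deg(Y,\mathcal V,y)=\#\{a\in\pi^{-1}(y):L(a)\subset\mathcal V\}.
\end{equation}

\smallskip

(iii) \emph{Uniform neighborhoods.} There is $r>0$, independent of $s$, such that each
$a\in\ov\D$ has a neighborhood $B_a\Subset\D'$ whose closure is mapped homeomorphically by $\pi$
onto the closed disk of radius $r$ about $\pi(a)$. Let $\mathcal V_a$ be the union of the
bounded components of the complement of the continuum $L(\pa B_a)$. Then $Y$ maps
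$\pa\mathcal V_a$ into the circle $\pi(\pa B_a)$, so $k=\deg(Y,\mathcal V_a,y)$ is constant for
$y\in\pi(B_a)$.

If $k=0$, the degree vanishes on each component of $\mathcal V_a$. By the Borsuk-Eilenberg
theorem \cite[Chapter IV]{Bu}, $Y-\pi(a)$ then has a continuous logarithm on $L(\pa B_a)$. This
logarithm is constant on each set $L(a')$, so it gives a continuous logarithm of $\pi-\pi(a)$ on
$\pa B_a$, which is absurd. Thus $k\geq1$.

On the other hand, $L(\D'\setminus\ov{B_a})$ is connected, avoids $L(\pa B_a)$ and approaches
$\pa\D'$. So it avoids $\mathcal V_a$. By \eqref{count}, $k=1$ and
$L(a')=[\mathcal V_a,\pi(a')]$ for all $a'\in B_a$.

\smallskip

(iv) \emph{Continuation.} Let $s'$ be such that $|Y_{s'}-Y_s|+|\pi_{s'}-\pi_s|<r/2$. For
$a'\in B_a$ with $|\pi_s(a')-\pi_s(a)|<r/2$, the map $Y_{s'}$ has degree one on $\mathcal V_a$
at $\pi_{s'}(a')$. We let $L'(a')$ be the corresponding component. If $a'$ is admissible for
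$a_1$ and $a_2$, the degree on $\mathcal V_{a_1}\cap\mathcal V_{a_2}$ is one at $s$, hence at
$s'$, so the two definitions agree. If $a'\in\mathcal N$, then $a'\in\mathcal V_a$ is an
isolated preimage of index one, so $L'(a')=\{a'\}$. Thus $s'$ is good. The size of this step
does not depend on $s$, and the proof is complete.
\end{proof}

\end{document}
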